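\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\CC}{\mathfrak C}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}
\title[Multiplicity one for symmetric pairs]{Twisted invariants and
multiplicity one for symmetric pairs over archimedean fields}
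\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a reductive group over a local field, $\theta$ an involution of
$G$, and $K$ an open subgroup of $G^\theta$. The symmetric pair $(G,K)$ is
called a Gelfand pair if no irreducible admissible representation of $G$
carries two independent $K$-invariant functionals. Van Dijk \cite{vD}
conjectured that this holds whenever $G$ is complex and connected.

Aizenbud and Gourevitch \cite{AG1} reduced such questions to a property of
invariant distributions on the tangent space of $G/K$, called regularity.
They conjectured that all symmetric pairs are regular. This was proved for
several classical families in \cite{AG1,AG2,AS} and for Sekiguchi's nice
pairs in \cite{Ai}. Rubio \cite{Ru} reduced the complex case to a short list.
The author recalls a 2026 preprint, by Y.~Li, J.~Xu and J.~Yu, which announces
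the remaining complex cases and hence van Dijk's conjecture. That preprint was
not consulted and is not used here, and no priority is claimed for its
statements.

As far as we know, these works leave two problems open. The first concerns
functionals which transform by a character of $K$. Even for
$GL_n\times GL_n\subset GL_{2n}$, the uniqueness theorem of Chen and Sun
\cite{CS} excludes a countable set of characters. The second is regularity
over $\R$. For example, it was not known whether
$Sp_{2m}(\R)\times Sp_{2n}(\R)\subset Sp_{2m+2n}(\R)$ is a Gelfand pair.

We solve the first problem for all complex groups. Namely, we prove that
$$
\dim\Hom_K(\pi,\psi)\le1
$$
for every symmetric pair with $G$ complex and connected, every irreducible
representation $\pi$, and \emph{every} character $\psi$ of $K$
(Theorem \ref{main}). In particular, the result of \cite{CS} has no
exceptional characters over $\C$. We solve the second problem for the
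classical groups, i.e.\ the general linear groups and the isometry groups of
forms over $\R$, $\C$ and $\mathbb H$ (Theorem \ref{real}). Regularity for
real spin groups, for real exceptional groups, and over $p$-adic fields is
not settled here.

Our setting is close to that of the paper \cite{EFM} of Etingof, Freund and Ma. They
start from a $\lambda$-twisted $\D$-module on $GL_N/(GL_p\times GL_q)$ and
pass to invariants twisted by a second parameter $\mu$. They compute in the
resulting space by arranging operators into matrices and commuting these with
the matrix $J$ which defines $\theta$. We observe that $\psi$-equivariant
distributions are linear functionals on a space of twisted invariants of the
same kind. Here $\lambda$ and $\mu$ are determined by the holomorphic and
antiholomorphic parts of $\psi$. So it suffices to show that a certain
involution acts trivially on this space. For classical groups this follows
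from a matrix computation in the classical limit, where the absolute value of
$\psi$ disappears. This is why no characters have to be excluded.

Three ingredients are borrowed. The filtration of Section 3 is that of
the Fock model, as in \cite{Ho}. The trace computations resemble those in the
Chevalley restriction theorems for commuting schemes \cite{CN,NP}. The use of
nilpotent orbits in Section 6 follows \cite{Se,AG1}.

Section 2 collects the results that we quote, and Section 3 passes from
distributions to twisted invariants. Real classical groups are treated in
Section 4 and complex groups in Section 5. Two exceptional pairs need a
separate argument, which occupies Section 6.

\section{Definitions and notations}

Representations are smooth, admissible and of moderate growth, and characters
are continuous. Distributions are tempered, and we regard them as generalized
functions. A distribution $\Phi$ is \emph{$(K,\psi)$-equivariant} if
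$\Phi(kx)=\psi(k)\Phi(x)$. Given an involution $\sigma$, we call a vector
\emph{odd} if $\sigma$ changes its sign.

Write $\g=\kk\oplus\p$ for the eigenspaces of $\theta$. For a complex pair,
let $\aaa\subset\p$ be a Cartan subspace, $M$ its centralizer in $K$, and
$\D$ the algebra of holomorphic differential operators on $\p$ with
polynomial coefficients. We use the basic results of Kostant and Rallis
\cite{KR} freely. In particular, the closed $K$-orbits in $\p$ are those which
meet $\aaa$, and an invariant polynomial is determined by its restriction to
$\aaa$.

We need the following four theorems.

\begin{theorem}[Gelfand--Kazhdan criterion, \cite{SZ}]\label{GK}
Let $\tau$ be an anti-involution of a real reductive group $G$ which preserves
$K$. Suppose that every distribution on $G$ satisfying
$\Phi(k_1g\,\tau(k_2))=\psi(k_1)\psi(k_2)\Phi(g)$ is $\tau$-invariant. Then
for every irreducible $\pi$,
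$$
\dim\Hom_K(\pi,\psi)\cdot\dim\Hom_K(\pi^\vee,(\psi\circ\tau)^{-1})\le1 .
$$
\end{theorem}

\begin{theorem}[Descent, {\cite[Theorem 3.1.1]{AG1}}]\label{descent}
Let a complex reductive group $L$, possibly disconnected, act on a smooth
affine variety $Y$, and let $\chi$ be a character of $L$. Suppose that for
every $y$ with closed orbit, the normal space to $Ly$ at $y$ carries no
nonzero $(L_y,\chi)$-equivariant distribution. Then $Y$ carries no nonzero
$(L,\chi)$-equivariant distribution.
\end{theorem}

A complex semisimple pair is \emph{nice} if its restricted root
multiplicities satisfy $m_\alpha+m_{2\alpha}\le2$. The irreducible nice pairs
are the split pairs, the group cases, EII,
$(\mathfrak{sl}_{2n},\mathfrak s(\mathfrak{gl}_n\oplus\mathfrak{gl}_n))$, and
$(\mathfrak{so}_{2n+2},\mathfrak{so}_{n+2}\oplus\mathfrak{so}_n)$.

\begin{theorem}[\cite{LS}]\label{nice}
For a nice pair with $K$ connected, an element of $\D$ which annihilates
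$\OO(\p)^K$ lies in $\D\kk$.
\end{theorem}

\begin{theorem}[First fundamental theorem, see \cite{Pr,Zu}]\label{FFT}
Let $V$ be a complex vector space, possibly with a nondegenerate symmetric or
skew form. Let $\mathcal B\subset\operatorname{End}V$ be a semisimple
subalgebra closed under adjoints. Let $L$ be the group of automorphisms of $V$
which preserve the form and commute with $\mathcal B$. Then the $L$-invariants
of a tuple of operators are generated by traces of words in these operators,
their adjoints, and elements of $\mathcal B$.
\end{theorem}

\section{Distributions and twisted invariants}

\subsection{The classical limit}

Let $K=K_c\exp\mathfrak s$ be a real reductive group acting on a Euclidean
space $E$. We assume that the compact group $K_c$ acts orthogonally and that
$\mathfrak s$ acts by self-adjoint operators. Let $\sigma$ be an orthogonal
transformation which normalizes this action and preserves $\psi$. We assume
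that $\sigma^2$ acts as an element of $\ker\psi$.

Let $\CC\subset E_\C$ be the scheme defined by the quadrics
$\langle Zv,v\rangle$, $Z\in\mathfrak s$. Let $\OO(\CC)_\psi$ be the
$K_c$-isotypic component of $\OO(\CC)$ on which a $\psi$-equivariant
functional can be nonzero. It consists of semi-invariants, and of invariants
if $\psi=1$.

\begin{proposition}\label{graded}
If $\sigma$ acts trivially on $\OO(\CC)_\psi$, then every
$(K,\psi)$-equivariant distribution on $E$ is $\sigma$-invariant.
\end{proposition}

\begin{proof}
Otherwise there is a nonzero odd equivariant distribution $\Phi$. Put
$\gamma=e^{-|v|^2/2}$. The functions $P\gamma$, with $P$ a polynomial, are
dense in the Schwartz space. Let $d$ be the least degree of a homogeneous $P$
with $\Phi(P\gamma)\ne0$. The vector field $L_Z$ of $Z\in\mathfrak s$
satisfies
$$
L_Z(P\gamma)=(L_ZP)\gamma-\langle Zv,v\rangle P\gamma ,
$$
and $\Phi$ is an eigenvector of $L_Z$. Hence
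$\Phi(\langle Zv,v\rangle P\gamma)=0$ when $\deg P=d-2$. So
$P\mapsto\Phi(P\gamma)$ is a nonzero, odd, $K_c$-equivariant functional on the
degree $d$ part of $\OO(\CC)$. This contradicts the hypothesis.
\end{proof}

\subsection{The complex case}

Now let $E=\p$ for a complex pair with $K$ connected. Let $\sigma$ be an
involution of $\g$ commuting with $\theta$. Choose a compact form of $\g$
stable under $\theta$ and $\sigma$, with conjugation $c$. The map
$v\mapsto(v,cv)$ identifies $E_\C$ with $\p\oplus\p$, where $K_c$ and $\sigma$
act diagonally. Then $\CC$ is the commuting scheme
$$
\CC=\{(X,Y)\in\p\oplus\p:\ [X,Y]=0\}.
$$

The map $b\mapsto b\gamma$ is a bijection from $\D$ onto the space of
functions $P\gamma$. The holomorphic and antiholomorphic vector fields of
$\kk$ become left and right multiplications. So a $(K,\psi)$-equivariant
distribution is determined by a functional on a space of the form
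$$
\bigl(\D/(\kk-\lambda)\D\bigr)^{\kk,\mu},
$$
where the superscript denotes eigenvectors for the adjoint action with
eigenvalue $\mu$. This is an analog of the functor of \cite{EFM}, without tensor factors,
evaluated on the universal twisted $\D$-module on $\p$.
Proposition \ref{graded} uses the associated graded space. For $\psi=1$ we
also need a statement before passing to the limit.

Let $\D^-$ be the space of odd $K$-invariant elements of $\D$.

\begin{proposition}\label{quantum}
An odd $K$-invariant distribution $\Phi$ on $\p$ with $\D^-\Phi=0$ is zero.
\end{proposition}

\begin{proof}
If $\Phi\ne0$, then $(b\Phi)(\gamma)\ne0$ for some $b\in\D$. The function
$\gamma$ is fixed by $K_c$ and $\sigma$. So this number is unchanged when $b$
is replaced by its projection to $\D^-$.
\end{proof}

\section{Classical symmetric pairs over $\R$}

\subsection{Notations}

Let $R$ be a finite dimensional semisimple $\R$-algebra with an
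anti-involution $*$. Let $\theta$ be an automorphism of $(R,*)$ with
$\theta^2=1$. Put
$$
G=\{g\in R:\ gg^*=1\},\qquad K=G^\theta .
$$
We call such a pair \emph{classical}. General linear groups arise when $*$
interchanges two simple factors of $R$.

Following \cite{AG1}, we call $g\in G$ \emph{admissible} if $\theta(g)g^{-1}$
is central, $\Ad(g)^2$ acts on $\p$ as an element of $K$, and $\Ad(g)$
preserves every closed $K$-orbit in $\p$. A pair is \emph{regular} if the
following holds for every admissible $g$. Whenever all $K$-invariant
distributions on the complement of the nilpotent cone in $\p/\p^K$ are
$g$-invariant, so are all $K$-invariant distributions on $\p/\p^K$.

\subsection{Regularity}

We prove a stronger, unconditional statement.

\begin{theorem}\label{real}
Let $(G,K)$ be a classical pair, and let $g\in G$ be admissible. Then every
$K$-invariant distribution on $\p$ is $\Ad(g)$-invariant. In particular, the
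pair is regular.
\end{theorem}

\begin{proof}
Choose a positive anti-involution of $R$ commuting with $*$ and $\theta$. Its
composition $\vartheta$ with $*$ is an automorphism of $R$ which induces a
Cartan involution of $G$. Write $g=ue^Z$ in polar form. Then $\theta Z-Z$ is
central, so $\Ad(e^Z)\in\Ad(K)$. We may therefore assume that $\sigma=\Ad(g)$
commutes with $\vartheta$.

Let $\p=\p_+\oplus\p_-$ be the decomposition under $\vartheta$. The scheme
$\CC$ of Section 3 consists of the pairs
$(X,Y)\in(\p_+)_\C\oplus(\p_-)_\C$ with $XY=YX$. We will show that $\sigma$
fixes a set of generators of $\OO(\CC)^{K_c}$.

First consider invariants of one variable. An element $X\in\p_\pm$ is
semisimple, so $\sigma X=\Ad(ke^Z)X$ with $k\in K_c$ and $Z\in\mathfrak s$.
Applying $\vartheta$ gives $\Ad(e^{2Z})X=X$. Hence $[Z,X]=0$ and
$\sigma X\in K_cX$. Thus $\sigma$ fixes $\OO(\p_+)^{K_c}$ and
$\OO(\p_-)^{K_c}$.

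Next let $V=R_\C$, with the form $\operatorname{Tr}(uv^*)$. Let $R_\C$ act on
$V$ by left multiplication. The group $\Gamma=(\mathbb Z/2)^2$ acts on $V$
through $\theta$ and $\vartheta$. Let $\mathcal B$ be the algebra generated by
$\Gamma$ and the right multiplications. It is semisimple and closed under
adjoints, and its commutant is $R_\C^\Gamma$. So the group $L$ of
Theorem \ref{FFT} is the complexification of $K_c$.

Since $X^*=-X$ and $Y^*=-Y$, the algebra $\OO(\CC)^{K_c}$ is generated by
$$
\tr(r\,\epsilon\,X^aY^b),\qquad \epsilon\in\Gamma,\quad
r\text{ a right multiplication}.
$$
If $a=0$ or $b=0$, this is an invariant of one variable. Let $a,b\ge1$. Every
$\epsilon\ne1$ anticommutes with $X$ or with $Y$. Moving that letter once
around the trace shows that the trace is zero. For $\epsilon=1$ the trace is
unchanged by conjugation by any element of $G$, because $G$ commutes with $r$.
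Now apply Proposition \ref{graded}.
\end{proof}

A pair is \emph{good} if $\tau(g)=\theta(g)^{-1}$ preserves every closed
$K$-double coset. By \cite[Theorem 7.4.5]{AG1}, if a pair is good and all its
descendants are regular, then all bi-$K$-invariant distributions on $G$ are
$\tau$-invariant. The descendants are centralizers of semisimple elements, so
those of a classical pair are classical. Theorem \ref{GK} now gives the
following.

\begin{corollary}\label{good}
For every good classical pair and every irreducible $\pi$ we have
$\dim\Hom_K(\pi,\C)\cdot\dim\Hom_K(\pi^\vee,\C)\le1$.
\end{corollary}

\subsection{Example}

Let $G=Sp_{2m+2n}(\R)$, and let $K=Sp_{2m}(\R)\times Sp_{2n}(\R)$ be the
centralizer of an involution $J$. A closed double coset $KgK$ is the same as a
conjugacy class of pairs $(J,gJg^{-1})$ which generate a semisimple
representation of the infinite dihedral group. The map $\tau$ interchanges the
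two involutions. Since they are conjugate, this does not change the
isomorphism class of the representation.

Every irreducible constituent has commutant $\R$ or $\C$ and an invariant
symmetric form. So the multiplicity spaces are symplectic, and the invariant
symplectic form is unique up to isomorphism. Hence the pair is good.
Conjugation by a block diagonal similitude of multiplier $-1$ preserves $K$
and takes $\pi$ to $\pi^\vee$. Therefore $(G,K)$ is a Gelfand pair.

\section{Complex symmetric pairs}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ be a connected complex reductive group with a holomorphic involution
$\theta$. Let $K$ be an open subgroup of $G^\theta$ and $\psi$ a character of
$K$. Then $\dim\Hom_K(\pi,\psi)\le1$ for every irreducible representation
$\pi$ of $G$.
\end{theorem}

We may and will assume that $K$ is connected. The theorem will be deduced
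from a statement about the tangent space.

\begin{theorem}\label{local}
Let $\sigma$ be an involution of $\g$ which commutes with $\theta$ and fixes
$\aaa$ pointwise. Let $\psi$ be a character of $K$ which is trivial on $M$ and
has $\sigma$-invariant differential. Then every $(K,\psi)$-equivariant
distribution on $\p$ is $\sigma$-invariant.
\end{theorem}

Note that such a $\sigma$ fixes every element of $\OO(\p)^K$.

\subsection{Reduction to the tangent space}

Let $A=\exp\aaa$, and let $T\supset A$ be a $\theta$-stable maximal torus. The
next lemma is well known.

\begin{lemma}
There is an involution $C$ of $G$ which inverts $T$ and commutes with
$\theta$.
\end{lemma}

\begin{proof}
Let $C_0$ be a Chevalley involution inverting $T$. Then
$\theta C_0\theta=\Ad(t)C_0$, where $t$ lies in the adjoint torus and
$t\,\theta(t)=1$. If a root $\alpha$ is fixed by $\theta$, then
$\g_{\pm\alpha}\subset\kk$, so $\alpha(t)=1$. The Satake diagram shows that
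the $\theta$-fixed part of the root lattice is generated by such roots and by
the elements $\alpha+\theta\alpha$. So $t$ is trivial on this sublattice,
which means that $t$ is the image of $s^2$ for some $s\in A$. Take
$C=\Ad(s)C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{local}]
Put $\tau(g)=C(g)^{-1}$. For semisimple $g$, the element $C(g)$ is conjugate
to $g^{-1}$. Comparing characters gives $\pi\circ C\cong\pi^\vee$. So the two
factors in Theorem \ref{GK} are equal, and it suffices to check its
hypothesis.

Let $L=(K\times K)\rtimes\langle\tau\rangle$ act on $G$, with $(k_1,k_2)$
acting by $g\mapsto k_1g\,\tau(k_2)$. Let $\chi$ be $\psi\boxtimes\psi$,
extended by $\chi(\tau)=-1$. We apply Theorem \ref{descent}. By \cite{Ri},
every closed orbit contains an element $a\in A$, and $\tau$ fixes $a$.

Let $G'$ be the identity component of the centralizer of $a^2$. It is
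$\theta$-stable; write $K'$, $\p'$ for the corresponding objects. The
involution $\iota=\Ad(a)C$ preserves $G'$ and commutes with $\theta$ there.
The stabilizer of $a$ contains the pairs $(k,\iota k)$, $k\in K'$. The normal
space is $\p'$, with slice $e^Xa$. On it $(k,\iota k)$ acts by $\Ad(k)$, and
$\tau$ acts by $-\iota$.

Thus $\tau$ acts by the involution $\sigma=\theta\iota$ of $\g'$, which fixes
$\aaa$ pointwise. The character of $K'$ is
$$
\psi'(k)=\psi(k)\,\psi(\iota k),
$$
which is $\sigma$-invariant. It is also trivial on $M$. Indeed, $M$ is the
product of a connected semisimple group and $T\cap K$, and $\iota$ inverts
$T$. By Theorem \ref{local}, $\p'$ carries no nonzero odd
$(K',\psi')$-equivariant distribution.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

We argue by induction on $\dim\g$. The space $\p$ is the sum of a central
part, which lies in $\aaa$, and the tangent spaces $\p_i$ of irreducible
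pairs. Each $\p_i$ meets $\aaa$ nontrivially, so $\sigma$ preserves it.
Testing a distribution on products of functions, we see that it is enough to
treat each $\p_i$ separately. The elements of $K$ which act trivially on $\p$
lie in $M$. So we may assume that the pair is irreducible and $G$ is adjoint.

If $\sigma$ acts on $\p$ as an element of $K$, then this element lies in $M$,
and there is nothing to prove. This happens when $\sigma|_\kk$ is inner and
either $\theta$ is inner or the pair is EIV. Indeed, by Schur's lemma $\sigma$
then differs from an element of $K$ by a scalar on each irreducible summand of
$\p$. For a Hermitian pair these scalars come from the center of $K$.
Otherwise the scalar is $\pm1$. The value $-1$ is realized in $K$ if $\theta$
is inner, and for EIV it is excluded by the cubic invariant.

\subsubsection{The case $\psi=1$}

For a nice pair, let $b\in\D^-$ and $f\in\OO(\p)^K$. Then $bf$ is an odd
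invariant, hence zero. So $b\in\D\kk$ by Theorem \ref{nice}, and
Proposition \ref{quantum} applies.

The remaining classical pairs are of types AII, AIII, BDI, CII and DIII. Let
$V$ be the standard representation. In type AII we have $K=Sp(V)$. In the
other types, $\theta$ is conjugation by an involution $J$ of $V$, which
anticommutes with $X$ and $Y$. As in Section 4,
\begin{equation}\label{super}
\tr(JX^aY^b)=0\quad\text{on }\CC\quad\text{if }a+b>0 .
\end{equation}
So outside type BDI, Theorem \ref{FFT} shows that $\OO(\CC)^K$ is generated by
the functions $\tr(X^aY^b)$.

In type BDI we have $K=SO(V_+)\times SO(V_-)$, with $\dim V_+>\dim V_-$. There
are further invariants, namely complete contractions involving the volume form
of $V_+$, of $V_-$, or of both. In each such contraction, two indices of the
same volume form are joined by a word $X^aY^b$ of even length. This word is a
symmetric matrix on $\CC$, so the contraction vanishes.

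Thus in all these types $\OO(\CC)^K$ is generated by the coefficients of
$\tr(sX+tY)^m$. These are polarizations of elements of $\OO(\p)^K$, so
$\sigma$ fixes them. Proposition \ref{graded} applies.

For FII, EIV, EVI and EIX the automorphism $\sigma|_\kk$ is inner. In type EVI
this is because it must preserve a half-spin representation of
$\mathfrak{so}_{12}$. The only pairs left are EIII and EVII, which are treated
in Section 6.

\subsubsection{The case $\psi\ne1$}

Now the pair is Hermitian. Since $K$ is connected and $\psi$ is
$\sigma$-invariant, $\sigma$ fixes the center of $\kk$. We may assume that
$\sigma|_\kk$ is not inner. Then $\sigma$ induces a nontrivial automorphism of
the Dynkin diagram of $\g$ which fixes the marked vertex. This leaves two
families. In each of them we exhibit an outer involution $\sigma_0$ which
fixes $\aaa$ and the center of $\kk$. Then $\sigma$ acts on $\p$ as an element
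of $\sigma_0M$. By Proposition \ref{graded}, it suffices to show that
$\sigma_0$ fixes all $K$-semi-invariants on $\CC$.

The first family is
$(\mathfrak{so}_{2m+2},\mathfrak{so}_{2m}\oplus\mathfrak{so}_2)$ with $m\ge3$.
Here $\sigma_0$ is a reflection of $\C^{2m}$ fixing $\aaa$. A point of $\CC$
consists of four vectors in $\C^{2m}$. Since $2m>4$, every $SO_{2m}$-invariant
of them is an $O_{2m}$-invariant.

The second family is
$(\mathfrak{sl}_{2n},\mathfrak s(\mathfrak{gl}_n\oplus\mathfrak{gl}_n))$.
Write $V=V_1\oplus V_2$ and
$$
X=\begin{pmatrix}0&x\\ y&0\end{pmatrix},\qquad
Y=\begin{pmatrix}0&\xi\\ \eta&0\end{pmatrix}.
$$
Let $\sigma_0$ transpose each of the four blocks.

\begin{lemma}
The involution $\sigma_0$ fixes every $K$-semi-invariant on $\CC$.
\end{lemma}

\begin{proof}
By symmetry we may consider the weights of one sign only. By the first
fundamental theorem for $SL_n\times SL_n$ (see \cite{DZ}), the semi-invariants
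of weight $m\ge0$ are spanned over the invariants by the coefficients of
$$
F(t)=\det\Bigl(\sum_w t_w\otimes B_w\Bigr).
$$
Here the $B_w:V_2\to V_1$ are words of odd length in $X,Y$, and the $t_w$ are
generic $m\times m$ matrices. The invariants are fixed, as in the case
$\psi=1$. A word is equal to its reverse on $\CC$, so $\sigma_0$ transposes
each $B_w$. Hence $\sigma_0$ takes $F(t)$ to $F(t^T)$, and we must show that
these are equal.

Let $\mathcal C$ be the commutative algebra of even polynomials in $X$ and
$Y$. It acts on $V_1$ and $V_2$, compatibly with $x$ and $\xi$. We have
$$
\sum_w t_w\otimes B_w=Px+Q\xi,\qquad P,Q\in\Mat_m(\mathcal C[t]).
$$
It suffices to prove the identity for formal power series in $t$ around the
point where $P=1$ and $Q=\operatorname{diag}(1,\dots,m)$. By Hensel's lemma,
$P^{-1}Q$ is diagonalizable over the completion of $\mathcal C[t]$ at this
point. So $P=S_1S_2$ and $Q=S_1DS_2$, with $S_1,S_2$ invertible and $D$
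diagonal.

By \eqref{super}, an element $c\in\mathcal C$ has the same trace on $V_1$ and
on $V_2$. Hence it has the same determinant $\nu(c)$ on both. Therefore
$$
F(t)=\nu(\det S_1)\,\nu(\det S_2)\prod_{i=1}^m\det(x+D_{ii}\,\xi).
$$
Transposing $t$ replaces $(S_1,D,S_2)$ by $(S_2^T,D,S_1^T)$, which does not
change this expression.
\end{proof}

\subsubsection{Conclusion}

It remains to prove Theorem \ref{local} for EIII and EVII with $\psi=1$. In
doing so we may assume it for all smaller $\g$.

\section{The pairs EIII and EVII}

\subsection{Nilpotent orbits}

Let $\E$ be the space of odd $K$-invariant distributions on $\p$. We have to
show that $\E=0$. The Killing form $Q$ and the dual Laplacian $\Delta$
generate a copy of $\mathfrak{sl}_2$ in $\D^K$. Its Cartan element is
$\mathrm{Eu}+\frac12\dim\p$, where $\mathrm{Eu}$ is the Euler field. Together
with the complex conjugate operators, we get an action of
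$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ on $\E$.

\begin{lemma}
The elements of $\E$ are supported on the nilpotent cone, and the action of
$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ on $\E$ is locally finite.
\end{lemma}

\begin{proof}
Let $P$ be a homogeneous invariant of positive degree. Apply
Theorem \ref{descent} to $K\rtimes\langle\sigma\rangle$ acting on
$\{P\ne0\}$. Every closed orbit contains a nonzero $X\in\aaa$. The normal
space at $X$ is the tangent space of the smaller pair given by the centralizer
of $X$. So the first claim follows from the induction hypothesis.

Tempered distributions have finite order, so $Q$ and $\bar Q$ act locally
nilpotently on $\E$. Since $\E$ is stable under the Fourier transform, so do
$\Delta$ and $\bar\Delta$. This implies local finiteness.
\end{proof}

Let $e\in\p$ be nilpotent, with a normal triple $(e,h,f)$. The normal space to
$Ke$ is $N\cong\p^f$, and its dual is $\p^e$. We have
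$\dim N=\dim\p-\frac12\dim Ge$. Let $-\lambda_i$ be the weights of $h$ on $N$.
Write $V_\lambda$ for the simple $\mathfrak{sl}_2$-module of highest weight
$\lambda$. The $\lambda_i$ correspond to those summands $V_\lambda\subset\g$
whose lowest vector lies in $\p$. For odd $\lambda$ these make up exactly half
of the multiplicity of $V_\lambda$, since the Killing form pairs them with the
others.

Suppose that $Ke$ is open in the support of a $K$-invariant distribution
$\Phi$. The top order transversal derivatives of $\Phi$ at $e$ give its
\emph{leading term}. This is a nonzero $K_e$-invariant element of
$$
S(N)\otimes\det N\otimes S(\bar N)\otimes\overline{\det N}.
$$
An operator $b\in\D$ multiplies the leading term by the restriction of its
principal symbol to $\p^e$. In particular, $b\Phi\ne0$ if this restriction is
nonzero.

\begin{lemma}\label{orbit}
Let $\mathcal F$ be a locally finite
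$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$-module of $K$-invariant distributions
supported on the nilpotent cone. Suppose that $Ke$ is open in the union of
their supports. Then
$$
\lambda_i>0\ \text{ for all }i,\qquad \sum_i(\lambda_i+2)\le\dim\p .
$$
If equality holds, some element of $\mathcal F$ has leading term in
$\det N\otimes\overline{\det N}$.
\end{lemma}

\begin{proof}
If some $\lambda_i=0$, then $Q$ is nonzero on $\p^e$. In that case $\Delta$
could not act locally nilpotently.

Choose a highest weight vector $\Phi\in\mathcal F$ which is nonzero near $e$.
One exists because $\mathcal F$ is generated by such vectors under
differential operators. Its eigenvalue under $\mathrm{Eu}$ is at least
$-\frac12\dim\p$. The linear map $\frac12\operatorname{ad}h-1$ kills $e$ and
has weights $-\frac12(\lambda_i+2)$ on $N$. So a monomial of multidegree
$(n_i)$ in the leading term satisfies
$$
\sum_i(1+n_i)(\lambda_i+2)\le\dim\p .
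$$
The same holds for the antiholomorphic multidegree.
\end{proof}

Below we use the lists of nilpotent orbits of $E_{6(-14)}$ and $E_{7(-25)}$
from \cite{Dj}; see also \cite[Chapter 9]{CM}.

\subsection{The pair EIII}

Here $\dim\p=32$, and $G^\theta=K$ in the adjoint group. Suppose that
$\E\ne0$, and apply Lemma \ref{orbit} to $\mathcal F=\E$. It gives
$\dim N\le10$. So $e$ has type $A_2+A_1$, $2A_2$, $A_3$ or $A_4$, and
$\dim N$ is $9$, $8$, $6$ or $2$ respectively.

\emph{Type $A_2+A_1$.} Here $\g=9V_0+8V_1+8V_2+6V_3+V_4$. Four of the
$\lambda_i$ equal $1$, three equal $3$, and the other two are at least $2$. So
$\sum(\lambda_i+2)\ge35$, a contradiction.

\emph{Type $2A_2$.} Here $\g=14V_0+8V_2+8V_4$. The inequality must be an
equality, with all eight $\lambda_i$ equal to $2$. This determines $\theta$ on
every summand, namely $\theta=\exp(\frac{\pi i}2\operatorname{ad}h)$. The same
holds for the triple of $\sigma e$. An element of $G$ which conjugates one
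triple to the other commutes with $\theta$, so it lies in $K$.

Hence some element of $\sigma K$ fixes $e$. It acts on
$\det N\otimes\overline{\det N}$ by a positive number. This contradicts the
last claim of Lemma \ref{orbit}, since the elements of $\E$ are odd.

\emph{Type $A_3$.} Here $\g=11V_0+V_2+8V_3+5V_4+V_6$. The centralizer of the
triple is $\mathfrak{sp}_4\oplus\C z$, and it lies in $\kk$ because all
$\lambda_i>0$. The element $z$ kills the summands of even highest weight. The
multiplicity space of $V_3$ is the sum of two irreducible four-dimensional
modules, on which $z$ acts by $1$ and $-1$. Exactly one of them occurs in $N$.
So $S(N)\otimes\det N$ has no $z$-invariants, a contradiction.

\emph{Type $A_4$.} Here $e$ is regular in $\p$. By \cite{KR}, the regular
nilpotent elements form a single $G^\theta$-orbit. So some element of
$\sigma K$ fixes the triple. The slice $e+\p^f$ maps isomorphically onto
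$\operatorname{Spec}\OO(\p)^K$, so this element acts trivially on $N$. Again
there is no odd leading term.

Thus $\E=0$.

\subsection{The pair EVII}

Here $\p=\J\oplus\J^*$, where $\J$ is the Albert algebra, and
$\kk=\mathfrak e_6\oplus\C$. We may assume that $\sigma$ interchanges $\J$ and
$\J^*$, since otherwise $\sigma|_\kk$ is inner. Put $\E'=\D^-\E$. By
Proposition \ref{quantum} it suffices to show that $\E'=0$. The space $\E'$
consists of $\sigma$-invariant distributions. It satisfies the hypotheses of
Lemma \ref{orbit}, because the adjoint action of $\mathfrak{sl}_2$ on $\D$ is
locally finite.

\subsubsection{Good points}

The Fourier transform along $\J^*$ identifies $\D$ with the algebra of
differential operators on $\J\oplus\J$. Let $W$ be either $\J\oplus\J^*$ or
$\J\oplus\J$. In both realizations $\mathfrak e_6$ acts by linear vector
fields. The center of $\kk$ acts by a linear vector field plus a constant.

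We define an $E_6$-invariant map $\rho:W\to\C^4$. On $\J\oplus\J^*$ its
components are $\det x$, $\det y$, $\langle x,y\rangle$ and
$\langle x^\#,y^\#\rangle$, where $\#$ denotes the adjugate. On $\J\oplus\J$
they are the coefficients of $\det(sx+t\xi)$. We call $w\in W$ \emph{good} if
$d\rho$ has rank $4$ at $w$ and the $E_6$-orbit of $w$ has codimension $4$.
This is an open condition.

\begin{lemma}\label{torsion}
For $b\in\D^-$ and a good point $w$, there is $\varphi\in\OO(W)$ with
$\varphi(w)\ne0$ and $\varphi b\in\D\kk$.
\end{lemma}

\begin{proof}
On the good locus, $\mathfrak e_6$ spans the tangent spaces to the fibers of
$\rho$. So there $\D/\D\kk$ is the pullback of $\D(\C^4)/\D(\C^4)\zeta$, where
$\zeta$ is induced by the center of $\kk$. The symbol of $\zeta$ is an
irreducible quadric. Hence $\D/\D\kk$ is torsion free over $\OO(W)$ on the
good locus. It remains to show that the class of $b$ is torsion.

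Near a generic point, the local solutions of the equations given by $\kk$ are
the functions of three variables. An invariant operator acts on them through
its radial part. This gives a homomorphism from $\D^K$ to a domain. Its kernel
consists of the operators whose classes are torsion.

In the first realization, $b$ kills $\OO(\p)^K$, so its radial part is zero.
Generic $K$-orbits in $\p$ are closed. Therefore $\delta b\in\D\kk$ for some
nonzero $\delta\in\OO(\p)^K$.

In the second realization, $\delta$ becomes $\delta(x,\partial_\xi)$, up to
rescaling of $\xi$. At a generic pair of diagonal elements $(x,\xi)$, every
diagonal $y$ occurs as the $\xi$-component of a covector conormal to the
orbit. The top degree part of $\delta(x,y)$ does not vanish identically on
diagonal pairs. So the radial part of $\delta$ is nonzero, and that of $b$ is
zero.
\end{proof}

\begin{lemma}\label{exclude}
Suppose that the orbit of $e=(x,y)$ is open in the union of the supports of
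the elements of $\E'$. Then $e$ is not a good point of $\J\oplus\J^*$.
Moreover, there is no $(\xi,\eta)\in\p^e$ such that $(x,\xi)$ is a good point
of $\J\oplus\J$.
\end{lemma}

\begin{proof}
Choose a homogeneous $b\in\D^-$ and $\Phi\in\E$ with $b\Phi\ne0$ near $e$. The
first claim is immediate from Lemma \ref{torsion}.

For the second, note that $b$ is homogeneous for the scalings of $\J$ and of
$\J^*$ separately. So we may take $\varphi$ in Lemma \ref{torsion} to be
bihomogeneous. Then $\varphi(x,\partial_y)$ kills $b\Phi$. But its symbol
$\varphi(x,\xi)$ is nonzero on $\p^e$, a contradiction.
\end{proof}

\subsubsection{Examples of good points}

The Jordan subalgebra $\Mat_3\subset\J$ gives a $\theta$-stable Levi
subalgebra $\mathfrak{sl}_6\subset\g$ of type $A_5''$. We write its elements
in blocks, as in Section 5. Recall the decompositions
\begin{gather*}
\J=(A\otimes B^*)\oplus(B\otimes C^*)\oplus(C\otimes A^*),\\
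\mathfrak e_6=\mathfrak{sl}(A)\oplus\mathfrak{sl}(B)\oplus\mathfrak{sl}(C)
\oplus(A\otimes B\otimes C)\oplus(A\otimes B\otimes C)^*,
\end{gather*}
where $A,B,C$ now denote three-dimensional spaces and $\Mat_3=A\otimes B^*$.
They show that a pair $(x,\xi)\in\Mat_3^2$ is good if the following three
conditions hold.
\begin{enumerate}
\item[i)] Its stabilizer in $SL_3\times SL_3$ has dimension $2$.
\item[ii)] Neither $x\omega_1+\xi\omega_2=0$ nor $\omega_1x+\omega_2\xi=0$ has
a nonzero solution in skew matrices.
\item[iii)] The three coefficients of $(sx+t\xi)^\#$ are linearly independent.
\end{enumerate}
Indeed, ii) says that the tangent space to the $E_6$-orbit contains both
copies of $B\otimes C^*$ and of $C\otimes A^*$. Then i) gives codimension $4$,
and iii) gives the rank of $d\rho$.

\begin{lemma}\label{examples}
The following points are good:
\begin{enumerate}
\item[(a)] $(1,\xi)\in\J\oplus\J$, where $\xi\in\Mat_3$ is cyclic;
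\item[(b)] $(E_{12}+E_{21},\ E_{13}+E_{31})\in\J\oplus\J$;
\item[(c)] $(E_{11}+E_{22},\ E_{21}+E_{32})\in\J\oplus\J^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Conditions i) and iii) are clear. Condition ii) holds because, for cyclic
$\xi$, all solutions of $\xi\omega=\omega\xi^T$ are symmetric.

(b) This pair is the sum of the indecomposable Kronecker modules of dimensions
$(1,2)$ and $(2,1)$. Its automorphism group has dimension $4$, and the two
determinants are independent characters of this group. This gives i). For ii),
the second and third rows of $x\omega_1+\xi\omega_2=0$ kill the first rows of
$\omega_1$ and $\omega_2$. The first row then kills the remaining entries. The
other equation is the transpose of this one. Finally, the adjugate is
$-s^2E_{33}+st(E_{23}+E_{32})-t^2E_{22}$.

(c) This element has Jordan type $(5,1)$ in $\mathfrak{sl}_6$, so it has type
$A_4$ and its $K$-orbit has codimension $4$. Scaling the isolated basis vector
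fixes it and multiplies $\det x$ by a nontrivial character. So its $E_6$-orbit
also has codimension $4$. On $\Mat_3^2$ the gradients of $\det x$, $\det y$,
$\tr(xy)$ and $\frac12\tr\bigl((xy)^2\bigr)$ at this point are
$$
(E_{33},0),\quad(0,E_{31}),\quad(E_{21}+E_{32},\,E_{11}+E_{22}),\quad
(E_{31},E_{21}).
$$
They are linearly independent.
\end{proof}

\subsubsection{Conclusion}

Suppose that $\E'\ne0$, and let $Ke$ be open in the union of the supports.
Since $\dim\p=54$, Lemma \ref{orbit} gives $\dim N\le18$. It also shows that
the centralizer of the triple lies in $\kk$. By \cite{Dj}, $e$ then has type
$A_2+A_1$, $(A_3+A_1)''$, $A_4$ or $A_5''$. These types contain $2$, $4$, $1$
and $2$ orbits respectively.

For $A_2+A_1$ we have $\g=16V_0+16V_1+16V_2+8V_3+V_4$ and $\dim N=16$. So
$\sum(\lambda_i+2)\ge24+20+16>54$, which is impossible. The orbit of type
$A_4$ is excluded by Lemmas \ref{exclude} and \ref{examples}(c).

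The other six orbits are represented in $\mathfrak{sl}_6$ by the signed Young
diagrams $(6^\pm)$ and $(4^\pm,2^\pm)$. Within each type they are
distinguished by the projection of $h$ to the center of $\kk$. The involution
$\sigma$ changes the sign of this projection and preserves the supports. So we
may assume that one of the following holds.

First, $e=(1,y)$ with $y\in\Mat_3$ nilpotent. Choose a cyclic matrix $\xi$
commuting with $y$. Then $(\xi,\xi y)\in\p^e$, and $(1,\xi)$ is good by
Lemma \ref{examples}(a).

Second, $e=(E_{12}+E_{21},\ E_{22}+E_{33})$, which has Jordan blocks of sizes
$4$ and $2$ with opposite signs. Then $\p^e$ contains
$(E_{13}+E_{31},\ E_{23}+E_{32})$, and the resulting pair $(x,\xi)$ is good by
Lemma \ref{examples}(b).

Both cases contradict Lemma \ref{exclude}. Hence $\E'=0$, and so $\E=0$. This
completes the proof of Theorem \ref{local}, and with it the proof of
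Theorem \ref{main}. \qed

\end{document}
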